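# Wick algebras are Cuntz–Toeplitz: the Jørgensen–Schmitt–Werner conjecture and the optimal spectral range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be the coefficient operator of a Wick algebra on $d<\infty$ generators. Suppose that $T$ is braided with $\|T\|<1$, or that $\|T_+\|+\|T_-\|<1$. We prove that the Fock representation is strictly positive and faithful on the universal C\*-algebra, and that this algebra is the Cuntz–Toeplitz algebra. The braided case settles the Jørgensen–Schmitt–Werner conjecture. The spectral condition is optimal, and the conclusions survive small non-braided perturbations. We also determine exactly which spectral intervals force Fock positivity.

## 1. Introduction

Let $H=\mathbb C^d$ and let $T$ be a self-adjoint operator on $H\otimes H$, with positive and negative parts $T_\pm$. The *Wick algebra* $\mathcal W(T)$ of [JSW2] is the unital \*-algebra with generators $a_1,\dots,a_d$ and relations
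$$a_i^*a_j=\delta_{ij}1+\sum_{k,l}\langle e_i\otimes e_l,\,T(e_j\otimes e_k)\rangle\,a_la_k^* .\tag{1}$$
Our $a_i$ are the creation operators. We write $\mathbf W(T)$ for the universal C\*-algebra of (1), when it exists. The compact group
$$G_T=\{u\in U(d):[u\otimes u,T]=0\}$$
acts on it by $\gamma_u(a_j)=\sum_i a_iu_{ij}$. The scalars in $G_T$ give the gauge action.

Let $T_i$ denote $T$ acting on tensor legs $i,i+1$. Call $T$ *braided* if $T_1T_2T_1=T_2T_1T_2$. Define operators on $H^{\otimes n}$ by
$$P_0=1,\qquad P_n=(1\otimes P_{n-1})R_n,\qquad R_n=1+T_1+T_1T_2+\dots+T_1\cdots T_{n-1}.\tag{2}$$
By [JSW2, Lemma 2.1.1], $P_n$ is self-adjoint, and it is the Gram matrix of the vectors $a_{i_1}\cdots a_{i_n}\Omega$ whenever $\Omega$ is a unit vector killed by all $a_i^*$.

The *Fock representation* is $a_i\mapsto\ell_i$, where $\ell_i\xi=e_i\otimes\xi$ and $H^{\otimes n}$ carries the form $\langle\cdot,P_n\,\cdot\rangle$. If all $P_n>0$, we denote these Hilbert spaces by $F_n$ and put $\mathcal F_T=\bigoplus_nF_n$. For $T=0$ the $\ell_i$ generate the Cuntz–Toeplitz algebra $\mathcal E_d\subset B(\mathcal F_0)$, and $\mathbf W(0)=\mathcal E_d$ [Co, Cu].

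### Previously known results

**Positivity.** The main theorem of [JSW2] states that all $P_n\ge0$ in each of three cases:

- $\|T\|\le\frac12$;
- $T\ge0$;
- $T$ is braided and $\|T\|\le1$.

The third case is due to Bożejko and Speicher [BS], who also proved $P_n>0$ when $T$ is braided and $\|T\|<1$. The kernel at $\|T\|=1$ was found in [JPS1]. These three conditions have remained the standard general criteria; see [CL].

**The universal C\*-algebra.** By [JSW1] and [JSW2, Theorem 2.4.4], $\mathbf W(T)\cong\mathcal E_d$ if $t_-\le T\le t_+$ and $\max(|t_+|,|t_-|)^2<1-t_++t_-$. This covers $\|T\|<\sqrt2-1$, and semidefinite $T$ with $\|T\|<(\sqrt5-1)/2$. The following conjecture is stated in [K] and [KOPWY], where it is attributed to [JSW1].

> **Conjecture.** If $T$ is braided and $\|T\|<1$, then $\mathbf W(T)\cong\mathcal E_d$.

It was proved for two $q$-commuting isometries [JPS2] and for $q$-twists of two Cuntz–Toeplitz algebras [KOPWY]. The latter paper records that it is open even for three $q$-commuting isometries. For $q_{ij}$-commuting isometries with $\max|q_{ij}|<1$, the Fock representation is known to be faithful [KP].

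**The Fock image.** For $T=q\cdot\mathrm{flip}$, the *image* of $\mathbf W(T)$ in the Fock representation is isomorphic to $\mathcal E_d$. Dykema and Nica [DN] proved this for $|q|<0.44$. Kuzmin [K], building on [KN], proved it for all $|q|<1$ using classification theory. Faithfulness of the Fock representation, and hence the conjecture even for this $T$, is left open in [K].

### New results

**Theorem A.** *Suppose that one of the following holds:*

- **(B)** *$T$ is braided and $\|T\|<1$;*
- **(S)** *$\|T_+\|+\|T_-\|<1$.*

*Then:*

1. *all $P_n>0$, and the Fock representation is bounded;*
2. *the Fock representation is faithful on $\mathbf W(T)$;*
3. *there is a degree-preserving unitary $U:\mathcal F_T\to\mathcal F_0$ with $U\,C^*(\ell_1,\dots,\ell_d)\,U^*=\mathcal E_d$.*

*Thus $\mathbf W(T)\cong\mathcal E_d$, and the isomorphism can be chosen $G_T$-equivariant. Moreover, conclusions 1–3 hold on an open set of self-adjoint operators that contains every $T$ satisfying (B) or (S).*

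Case (B) proves the conjecture. It covers the relations $a_i^*a_j=\delta_{ij}+q_{ij}a_ja_i^*$ whenever $q_{ij}=\overline{q_{ji}}$ and $\max|q_{ij}|<1$. For constant $q_{ij}=q$ the isomorphism is $U(d)$-equivariant. Case (S) replaces $\sqrt2-1$ by $\frac12$, and $(\sqrt5-1)/2$ by $1$.

Since $\{\|T\|\le q\}$ is compact, the openness statement shows that the braid relation need only hold approximately.

**Corollary.** *For every $d$ and $q<1$ there is $\varepsilon>0$ such that conclusions 1–3 hold whenever $\|T\|\le q$ and $\|T_1T_2T_1-T_2T_1T_2\|<\varepsilon$.*

The second theorem says exactly what spectral bounds alone imply.

**Theorem B.** *Let $d\ge2$ and $\alpha,\beta\ge0$.*

1. *All $P_n\ge0$ for every $T$ with $-\alpha\le T\le\beta$ if and only if $\alpha=0$ or $\alpha+\beta\le1$.*
2. *$\mathbf W(T)$ exists and is isomorphic to $\mathcal E_d$ for every $T$ with $-\alpha\le T\le\beta$ if and only if $\alpha+\beta<1$.*

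For example, the Temperley–Lieb–Wick relations of [JSW2] have $T=qd\cdot p$ with $p$ a rank-one projection. Their Fock representation is therefore positive exactly for $q\ge-1/d$, necessity coming from $P_2=1+T$. The range obtained in [JSW2] was $q>-1/(2d)$.

**Method.** We transport solutions of (1) along a path of coefficients by a differential equation, in the spirit of Moser's path method [M]. Section 3 shows that this works whenever the linearized relations can be solved uniformly in all representations. Sections 4 and 5 solve them under (S) and (B). No classification theory is used.

## 2. Notation

All C\*-algebras and homomorphisms are unital, and the zero algebra is allowed. Let $A$ be a C\*-algebra. A *matrix over $A$* is an element $y\in B(H',H'')\otimes A$, where $H',H''$ are finite-dimensional Hilbert spaces. Put
$$\sigma(y)=1_H\otimes y .$$
The map $\sigma$ preserves products, adjoints and norms. For a scalar matrix $c:H^{\otimes m}\to H^{\otimes n}$ we have
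$$(c\otimes1)\,\sigma^m(y)=\sigma^n(y)\,(c\otimes1),\tag{3}$$
since both sides equal $c\otimes y$. For square $y$, write $\operatorname{Re}y=(y+y^*)/2$.

We regard $x=(x_1,\dots,x_d)\in A^d$ as a row, that is, as an element of $B(H,\mathbb C)\otimes A$. Put $x^{(0)}=1$ and
$$x^{(n)}=x\,\sigma(x)\cdots\sigma^{n-1}(x).$$
This is the row with entries $x_{i_1}\cdots x_{i_n}$. The relations (1) become
$$\Phi_T(x):=x^*x-1-\sigma(x)T\sigma(x)^*=0 .$$
We call such a row a *$T$-solution*. The derivative of $\Phi_T$ at $x$ is the real-linear map
$$L_{T,x}:A^d\to M_d(A)_{sa},\qquad L_{T,x}(\delta)=2\operatorname{Re}\big(x^*\delta-\sigma(\delta)T\sigma(x)^*\big).$$

Every $T$-solution satisfies $\|x\|^2\le1+\|T_+\|\,\|x\|^2$. Hence, as in [JSW2, §2.4], if $\|T_+\|<1$ then
$$\|x\|^2\le(1-\|T_+\|)^{-1}.\tag{4}$$
In that case $\mathbf W(T)$ exists, although a priori it might be zero.

## 3. A deformation principle

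An *admissible map* $\Lambda(x,E)$ is a row of $d$ noncommutative polynomials in the letters $x_i,x_i^*,E_{ij}$, in which each monomial contains exactly one of the letters $E_{ij}$. We evaluate it at $x\in A^d$ and $E\in M_d(A)_{sa}$.

**Definition 3.1.** $T$ is *regular* if $\|T_+\|<1$ and there are an admissible $\Lambda$ and a constant $c<1$ such that
$$\|L_{T,x}(\Lambda(x,E))-E\|\le c\|E\|\tag{5}$$
for every $A$, every $T$-solution $x\in A^d$ and every $E\in M_d(A)_{sa}$.

**Remark 3.2.** It suffices to prove (5) for a finite formula of the same kind that also involves matrix entries of continuous functions of $x^*x$ or $xx^*$. The functions must be defined on fixed compact intervals containing the relevant spectra for all solutions. Indeed, by (4), replacing them by close polynomial approximations changes $c$ arbitrarily little. Adjoints may also be used, since $E_{ij}^*=E_{ji}$.

**Proposition 3.3.** *Every regular $T$ is the centre of an open ball $\mathcal U$ of regular operators with the following property. For all $S,S'\in\mathcal U$ there is a $(G_S\cap G_{S'})$-equivariant isomorphism $\mathbf W(S')\to\mathbf W(S)$.*

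*Proof.* **Step 1: openness.** Take $\Lambda$ and $c$ as in (5), and fix $c<c'<1$. We claim that (5) holds, with the same $\Lambda$ and with constant $c'$, for all $S$ near $T$.

Otherwise there are $S^k\to T$, $S^k$-solutions $x^k$ in algebras $A_k$, and self-adjoint $E^k$ of norm one, such that
$$\|L_{S^k,x^k}(\Lambda(x^k,E^k))-E^k\|>c'.$$
By (4) we may assume that $(x^k)$ is bounded. In $\prod A_k/\bigoplus A_k$ these sequences define a $T$-solution $x$ and a self-adjoint $E$ of norm one. For this pair the left side of (5) is at least $c'$, a contradiction.

Choose a ball $\mathcal U$ on which the claim holds and on which $\|S_+\|$ stays below a constant less than $1$.

**Step 2: symmetry.** Fix $S,S'\in\mathcal U$. Put $S(t)=S+t(S'-S)$ and $\Gamma=G_S\cap G_{S'}$. For $u\in\Gamma$, (3) gives
$$\Phi_{S(t)}(xu)=u^*\Phi_{S(t)}(x)u,\qquad L_{S(t),xu}(\delta u)=u^*L_{S(t),x}(\delta)u .$$
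So the admissible map $\Lambda(xu,u^*Eu)u^*$ also satisfies (5) with constant $c'$ for every $S(t)$, $0\le t\le1$. The same is true of its average over $u\in\Gamma$. We may therefore assume that
$$\Lambda(xu,u^*Eu)=\Lambda(x,E)u\qquad(u\in\Gamma).$$

**Step 3: the flow.** Fix $A$. Define a bounded real-linear operator on $M_d(A)_{sa}$ by
$$M_{t,x}(E)=L_{S(t),x}(\Lambda(x,E)).$$
It depends polynomially on $(t,x)$. On the open set $\mathcal O=\{(t,x)\in\mathbb R\times A^d:\|1-M_{t,x}\|<1\}$, define the smooth vector field
$$v(t,x)=\Lambda\Big(x,\;M_{t,x}^{-1}\big(\sigma(x)(S'-S)\sigma(x)^*\big)\Big).$$
Along any integral curve $\dot x=v(t,x)$,
$$\frac{d}{dt}\Phi_{S(t)}(x(t))=L_{S(t),x}(v)-\sigma(x)(S'-S)\sigma(x)^*=0 .\tag{6}$$

The closed set $\Sigma=\{(t,x):0\le t\le1,\ \Phi_{S(t)}(x)=0\}$ is contained in $\mathcal O$. On $\Sigma$ we have (4) and $\|M_{t,x}^{-1}\|\le(1-c')^{-1}$, so $v$ is bounded there.

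By the Picard–Lindelöf theorem, a unique local integral curve passes through each point of $\Sigma$. By (6) it stays in $\Sigma$ while $0\le t\le1$. Its speed is bounded, so it has a limit in $\Sigma\subset\mathcal O$ at any endpoint in $[0,1]$ and can be continued. It therefore exists on all of $[0,1]$. Flowing from time $0$ to time $1$ gives a bijection
$$\Psi_A:\{S\text{-solutions in }A\}\to\{S'\text{-solutions in }A\}.$$

**Step 4: naturality.** On $\Sigma$ we have $M_{t,x}^{-1}=\sum_k(1-M_{t,x})^k$. Thus $v(t,x)$ is the norm limit of \*-polynomials in $x$ that do not depend on $A$. Every homomorphism $\varphi:A\to B$ therefore maps integral curves in $\Sigma$ to integral curves, so $\varphi\circ\Psi_A=\Psi_B\circ\varphi$. By Step 2, $v(t,xu)=v(t,x)u$, and hence $\Psi_A(xu)=\Psi_A(x)u$ for $u\in\Gamma$.

Let $a$ and $a'$ be the generating rows of $\mathbf W(S)$ and $\mathbf W(S')$. Universality gives homomorphisms $\theta:\mathbf W(S')\to\mathbf W(S)$ and $\theta':\mathbf W(S)\to\mathbf W(S')$ with
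$$\theta(a')=\Psi(a),\qquad\theta'(a)=\Psi^{-1}(a').$$
By naturality, $\theta\theta'(a)=\Psi^{-1}(\theta(a'))=a$, and likewise $\theta'\theta(a')=a'$. So $\theta$ is an isomorphism. Finally,
$$\gamma_u\theta(a')=\Psi(au)=\Psi(a)u=\theta\gamma_u(a')\qquad(u\in\Gamma).\qquad\square$$

## 4. Regularity under the spectral condition

**Proposition 4.1.** *If $\|T_+\|+\|T_-\|<1$, then $T$ is regular.*

*Proof.* Choose $\beta>\|T_+\|$ with $\rho:=\beta+\|T_-\|<1$. Let $x$ be a $T$-solution and put $y=(1-\beta)^{1/2}x$. Then
$$y^*y=1-\beta+\sigma(y)T\sigma(y)^*.$$
Together with (4), this gives
$$0<1-\rho\le y^*y\le\frac{1-\beta}{1-\|T_+\|}<1 .\tag{7}$$

Put $C=(1-y^*y)^{1/2}$ and $C_*=(1-yy^*)^{1/2}$, so that $Cy^*=y^*C_*$. Consider the two block rows of the Halmos dilation of $y$,
$$V=(\,y\quad C_*\,),\qquad V'=(\,C\quad -y^*\,).$$
They satisfy $VV^*=1$, $V'V'^*=1$ and $V'V^*=0$.

Let $D=(\beta-T)\oplus\beta$, acting on $H^{\otimes2}\oplus H=H\otimes(H\oplus\mathbb C)$. Then $0\le D\le\rho$, and block multiplication gives
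$$\sigma(V)D\sigma(V)^*=\beta-\sigma(y)T\sigma(y)^*=C^2,\qquad\sigma(V)(1-D)\sigma(V)^*=y^*y,\tag{8}$$
$$\sigma(V')D\sigma(V)^*=-\sigma(C)T\sigma(y)^*.\tag{9}$$

For a row $K\in A^d$, define
$$Z(K)=\sigma\big(V^*KV'-V'^*K^*V\big).$$
This is skew-adjoint, and $\sigma(V)Z(K)=\sigma(KV')$. Also $\|Z(K)\|\le\|K\|$, because $\binom{V}{V'}$ is a coisometry. Next define the real-linear map $N:A^d\to A^d$ by
$$N(K)=-\,y(y^*y)^{-1}\,\sigma(V)\,(1-D)\,Z(K)\,D\,\sigma(V)^*\,C^{-1}.$$
By (8), both $y(y^*y)^{-1}\sigma(V)(1-D)^{1/2}$ and $D^{1/2}\sigma(V)^*C^{-1}$ are contractions. Therefore
$$\|N(K)\|\le\|(1-D)^{1/2}Z(K)D^{1/2}\|\le\sqrt\rho\,\|K\|.\tag{10}$$

By (9),
$$\sigma(KC)T\sigma(y)^*=-\sigma(V)Z(K)D\sigma(V)^*,$$
while the definition of $N$ gives
$$y^*N(K)C=-\sigma(V)(1-D)Z(K)D\sigma(V)^*.$$
These two expressions have the same real part, since $DZ(K)D$ is skew-adjoint. Hence
$$L_{T,y}(KC)=2\operatorname{Re}\big(y^*(K-N(K))C\big).\tag{11}$$

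Given $E=E^*$, put
$$K_0=\tfrac12\,y(y^*y)^{-1}EC^{-1},\qquad\delta=\sum_{j=0}^{m-1}N^j(K_0)\,C .$$
Then (11) telescopes to
$$L_{T,x}\big((1-\beta)^{1/2}\delta\big)=L_{T,y}(\delta)=E-2\operatorname{Re}\big(y^*N^m(K_0)C\big).$$
By (7) and (10), the last term has norm at most $c_0\rho^{m/2}\|E\|$, where $c_0$ depends only on $T$ and $\beta$. Fix $m$ with $c_0\rho^{m/2}<1$. By (7), Remark 3.2 applies to the formula for $\delta$. $\square$

## 5. Regularity in the braided case

Throughout this section $T$ is braided and $\|T\|\le q$, where $0<q<1$. Put $\mu=(1-q)^{-1}$.

We use the following facts from [BS]; see also [JSW2, §2.6]. For $w\in S_n$ with reduced expression $s_{i_1}\cdots s_{i_k}$, the operator $T_w=T_{i_1}\cdots T_{i_k}$ depends only on $w$. Thus $T_{vw}=T_vT_w$ when lengths add. Moreover,
$$P_n=\sum_{w\in S_n}T_w>0 .$$

Put $Y_n=T_1\cdots T_n$, so that $\|Y_n\|\le q^n$. The braid relation gives $Y_nT_i=T_{i+1}Y_n$ for $i<n$. Hence $Y_n(P_n\otimes1)=(1\otimes P_n)Y_n$, and by functional calculus
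$$Y_n(P_n^{s}\otimes1)=(1\otimes P_n^{s})Y_n\qquad(s\in\mathbb R).\tag{12}$$

### 5.1. The Gram operators are almost multiplicative

Let $\mathrm{Sh}_{k,n-k}=\sum_vT_v$, where $v$ runs over the permutations that are increasing on $\{1,\dots,k\}$ and on $\{k+1,\dots,n\}$. These are the minimal representatives of the left cosets of $S_k\times S_{n-k}$, so
$$P_n=\mathrm{Sh}_{k,n-k}\,(P_k\otimes P_{n-k}).\tag{13}$$
For $k=1$ or $k=n-1$ they have lengths $0,1,\dots,n-1$, so $\|\mathrm{Sh}_{k,n-k}\|\le\mu$. The positive operator $(P_k\otimes P_{n-k})^{-1/2}P_n(P_k\otimes P_{n-k})^{-1/2}$ is similar to $\mathrm{Sh}_{k,n-k}$, so for these $k$ it is at most $\mu$. Iterating, we get
$$P_{n+j}\le\mu^j\,P_n\otimes1_{H^{\otimes j}},\qquad P_{n+j}\le\mu^j\,1_{H^{\otimes j}}\otimes P_n .\tag{14}$$
In particular the Fock row $\ell$ is bounded, and it is a $T$-solution in $B(\mathcal F_T)$.

Let $w_k$ be the longest element of $S_k$. Define $Q_0=1$ and $Q_k=(-1)^kP_k^{-1}T_{w_k}$. The identity in the next lemma is a form of the antipode identity for braided shuffles. It is related to the Euler–Solomon formula used in [BS].

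**Lemma 5.1.** *The $Q_k$ are self-adjoint, and for $n\ge1$,*
$$\sum_{k=0}^nQ_k\otimes P_{n-k}^{-1}=0=\sum_{k=0}^nP_{n-k}^{-1}\otimes Q_k .\tag{15}$$
*Moreover,*
$$\kappa:=\sum_{k\ge0}(k+1)\mu^k\|Q_k\|<\infty .$$

*Proof.* By (13),
$$P_n(Q_k\otimes P_{n-k}^{-1})=(-1)^k\,\mathrm{Sh}_{k,n-k}(T_{w_k}\otimes1)=(-1)^k\sum_{w\in\mathcal D_k}T_w,$$
where $\mathcal D_k$ consists of the $w$ with $w(1)>\dots>w(k)$ and $w(k+1)<\dots<w(n)$. Suppose that $w$ lies in some $\mathcal D_k$, and let $w(j)=1$. Then $w$ lies in exactly two of these sets, namely $\mathcal D_{j-1}$ and $\mathcal D_j$. The sum over $k$ therefore vanishes, which is the first identity.

Consider the algebra of formal series $\prod_nB(H^{\otimes n})$ with product $\otimes$. Every series with constant term $1$ is invertible. So the left inverse $\sum Q_n$ of $\sum P_n^{-1}$ is also a right inverse, which is the second identity. Self-adjointness of $Q_n$ follows from (15) by induction.

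Put $p_n=\|P_n^{-1}\|$, so that $\|Q_k\|\le q^{k(k-1)/2}p_k$. For $n\ge2$, (15) reads
$$P_n^{-1}\big(1+(-1)^nT_{w_n}\big)=-\sum_{k=1}^{n-1}Q_k\otimes P_{n-k}^{-1}.$$
Since $\|T_{w_n}\|\le q$, this gives $p_n\le\mu\sum_{k=1}^{n-1}p_kp_{n-k}$. As $p_1=1$, comparison with the Catalan recursion yields $p_n\le(4\mu)^{n-1}$. Hence $\|Q_k\|\le q^{k(k-1)/2}(4\mu)^k$, and $\kappa<\infty$. $\square$

**Lemma 5.2.** *For all $n,m\ge0$, we have $P_n\otimes P_m\le\kappa\,P_{n+m}$.*

Bounds of this kind for $n=1$ go back to [DN] and [B]. What matters here is that $\kappa$ is independent of both $n$ and $m$.

*Proof.* Since $\kappa\ge1$, we may assume $n,m\ge1$. Inverting $\sum Q_k$ by the geometric series gives
$$P_{n+m}^{-1}=\sum(-Q_{k_1})\otimes\dots\otimes(-Q_{k_r}),$$
where the sum runs over all compositions $k_1+\dots+k_r=n+m$ into positive parts. In each composition, either a block ends at leg $n$, or one block has $i\ge1$ legs among the first $n$ and $j\ge1$ legs among the last $m$. Hence
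$$P_{n+m}^{-1}=P_n^{-1}\otimes P_m^{-1}-\sum_{i=1}^n\sum_{j=1}^mP_{n-i}^{-1}\otimes Q_{i+j}\otimes P_{m-j}^{-1}.$$
We have $-Q_{i+j}\le\|Q_{i+j}\|$. By (14), $P_{n-i}^{-1}\otimes1\le\mu^iP_n^{-1}$ and $1\otimes P_{m-j}^{-1}\le\mu^jP_m^{-1}$. Therefore
$$P_{n+m}^{-1}\le\Big(1+\sum_{i,j\ge1}\mu^{i+j}\|Q_{i+j}\|\Big)P_n^{-1}\otimes P_m^{-1}\le\kappa\,P_n^{-1}\otimes P_m^{-1}.$$
Now take inverses. $\square$

### 5.2. Words in an arbitrary representation

**Lemma 5.3.** *Let $\lambda=\prod_{n\ge1}(1+\sqrt{\mu\kappa}\,q^n)<\infty$. Every $T$-solution $x$ satisfies*
$$\|x^{(n)}P_n^{-1/2}\|\le\lambda\qquad(n\ge0).$$

*Proof.* We first show that for $n\ge1$,
$$x^*x^{(n)}=\sigma(x^{(n-1)})R_n+\sigma(x^{(n)})\,Y_n\,\sigma^n(x^*).\tag{16}$$
For $n=1$ this is the relation $\Phi_T(x)=0$. For the inductive step, multiply (16) on the right by $\sigma^n(x)$ and substitute
$$\sigma^n(x^*x)=1+\sigma^{n+1}(x)\,T_{n+1}\,\sigma^{n+1}(x^*).$$
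By (3), the right side becomes
$$\sigma(x^{(n)})(R_n\otimes1+Y_n)+\sigma(x^{(n+1)})Y_{n+1}\sigma^{n+1}(x^*).$$
Since $R_n\otimes1+Y_n=R_{n+1}$, this proves (16).

Put $\xi_n=x^{(n)}P_n^{-1/2}$, $\lambda_n=\|\xi_n\|$ and $J_n=P_n^{-1/2}\sigma(P_{n-1}^{1/2})$. Lemma 5.2 gives $\|J_n\|\le\sqrt\kappa$. Since $x^{(n)}=x\,\sigma(x^{(n-1)})$,
$$J_n^{-1}\xi_n^*\xi_nJ_n=\sigma(\xi_{n-1}^*)\;x^*x^{(n)}\;P_n^{-1}\sigma(P_{n-1}^{1/2}).$$
Insert (16). In the first term use $R_nP_n^{-1}=\sigma(P_{n-1}^{-1})$. In the second use
$$Y_n\,\sigma^n(x^*)\,P_n^{-1/2}=\sigma(P_n^{-1/2})\,Y_n\,\sigma^n(x^*),$$
which follows from (3) and (12). The result is
$$J_n^{-1}\xi_n^*\xi_nJ_n=\sigma(\xi_{n-1}^*\xi_{n-1})+\sigma(\xi_{n-1}^*\xi_n)\,Y_n\,\sigma^n(x^*)\,J_n .$$
The left side has spectral radius $\lambda_n^2$, and $\|x\|\le\sqrt\mu$ by (4). Hence
$$\lambda_n^2\le\lambda_{n-1}^2+\sqrt{\mu\kappa}\,q^n\lambda_{n-1}\lambda_n .$$
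It follows that $\lambda_n\le(1+\sqrt{\mu\kappa}\,q^n)\lambda_{n-1}$: this is trivial if $\lambda_n\le\lambda_{n-1}$, and otherwise we divide by $\lambda_n$. Finally, $\lambda_0\le1$. $\square$

### 5.3. Faithfulness of the Fock representation

**Proposition 5.4.** *For every $T$-solution $x$ and every $f\in\mathcal W(T)$,*
$$\|f(x)\|\le\|f(\ell)\|.$$

*Proof.* Let $f$ have degree at most $h$. Wick ordering does not increase the degree, so
$$f=\sum_{n,m}a^{(n)}\,c_{n,m}\,a^{(m)*},$$
with scalar matrices $c_{n,m}:H^{\otimes m}\to H^{\otimes n}$ that vanish for $n+m>h$. By Lemma 5.3,
$$\|f(x)\|\le\lambda^2\sum_{n,m}\|P_n^{1/2}c_{n,m}P_m^{1/2}\|.\tag{17}$$

We now recover the coefficients from $f(\ell)$. The operator $\ell^{(j)}$ maps $H^{\otimes j}\otimes F_k$ to $F_{j+k}$ as the identity on tensors. Its adjoint therefore acts on $F_{j+k}$ as $(1\otimes P_k^{-1})P_{j+k}$, and it kills $F_m$ for $m<j$. So the block of $f(\ell)$ from $F_m$ to $F_n$ is $X_{n,m}P_m$, where
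$$X_{n,m}=\sum_{k=0}^{\min(n,m)}c_{n-k,m-k}\otimes P_k^{-1}.$$
The norm of this block, taken in the Fock inner products, is $\|P_n^{1/2}X_{n,m}P_m^{1/2}\|$. It is at most $\|f(\ell)\|$.

The second identity in (15) inverts the last formula:
$$c_{n,m}=\sum_{k=0}^{\min(n,m)}X_{n-k,m-k}\otimes Q_k .$$
By (14),
$$\|P_n^{1/2}c_{n,m}P_m^{1/2}\|\le\sum_k\mu^k\,\|Q_k\|\,\|P_{n-k}^{1/2}X_{n-k,m-k}P_{m-k}^{1/2}\|\le\kappa\,\|f(\ell)\|.$$
Together with (17), this gives
$$\|f(x)\|\le\lambda^2\kappa\,(h+1)^2\,\|f(\ell)\|.$$

We finish with the power trick familiar from applications of Haagerup's inequality [H]. Applied to $(f^*f)^r$, the last estimate reads
$$\|f(x)\|^{2r}\le\lambda^2\kappa\,(2rh+1)^2\,\|f(\ell)\|^{2r}.$$
Take $2r$-th roots and let $r\to\infty$. $\square$

**Corollary 5.5.** *Every $T$-solution $x$ satisfies $\kappa^{-1}\le x^*x\le\mu$. The row $z=x(x^*x)^{-1}$ satisfies*
$$\|z^{(n)}P_n^{1/2}\|\le\sqrt\kappa\qquad(n\ge0).$$

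*Proof.* By Proposition 5.4 there is a C\*-homomorphism with $\ell_i\mapsto x_i$, so it suffices to treat $x=\ell$. The bounds on $\ell^*\ell$ are Lemma 5.2 with $n=1$, and (14).

The operator $z^*$ is the left inverse of $\ell$ that vanishes on $(\operatorname{ran}\ell)^\perp=F_0$. Hence $z^{(n)*}$ kills $F_k$ for $k<n$, and maps $F_{n+m}$ to $H^{\otimes n}\otimes F_m$ as the identity on tensors. For $\eta\in F_{n+m}$, Lemma 5.2 gives
$$\|(P_n^{1/2}\otimes1)z^{(n)*}\eta\|^2=\langle\eta,(P_n\otimes P_m)\eta\rangle\le\kappa\,\|\eta\|^2_{F_{n+m}}.$$
The images for different $m$ are orthogonal, so the bound follows. $\square$

### 5.4. The linearized relations

**Proposition 5.6.** *If $T$ is braided and $\|T\|<1$, then $T$ is regular.*

*Proof.* Let $x$ be a $T$-solution and $z=x(x^*x)^{-1}$. Define $N:A^d\to A^d$ by
$$N(\delta)=z\,\sigma(\delta)\,T\,\sigma(x)^*.$$
Since $x^*z=1$, we have
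$$L_{T,x}(\delta)=2\operatorname{Re}\big(x^*(\delta-N(\delta))\big).$$
Induction using (3) gives
$$N^n(\delta)=z^{(n)}\,\sigma^n(\delta)\,T_n\cdots T_1\,\sigma(x^{(n)})^*.$$
Now $T_n\cdots T_1=Y_n^*=(P_n^{1/2}\otimes1)\,Y_n^*\,(1\otimes P_n^{-1/2})$ by (12). Using (3) again,
$$N^n(\delta)=\big(z^{(n)}P_n^{1/2}\big)\;\sigma^n(\delta)\;Y_n^*\;\sigma\big(x^{(n)}P_n^{-1/2}\big)^*.$$
Lemma 5.3 and Corollary 5.5 therefore give $\|N^n\|\le\sqrt\kappa\,\lambda\,q^n$.

Given $E=E^*$, put $\delta=\frac12\sum_{j=0}^{m-1}N^j(zE)$. Then
$$\|L_{T,x}(\delta)-E\|=\|\operatorname{Re}\big(x^*N^m(zE)\big)\|\le\sqrt\mu\,\kappa\,\lambda\,q^m\|E\|.$$
Fix $m$ so that this constant is less than $1$. The only non-polynomial ingredient in $\delta$ is $(x^*x)^{-1}$, and the spectrum of $x^*x$ lies in $[\kappa^{-1},\mu]$. So Remark 3.2 applies. $\square$

## 6. Proofs of the theorems

### Proof of Theorem A

By Proposition 3.3, the regular operators form an open set. Conditions (B) and (S) are preserved under $T\mapsto tT$ for $0\le t\le1$. By Propositions 4.1 and 5.6, every $T$ satisfying (B) or (S) is therefore joined to $0$ by a segment of regular operators.

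Let $\mathcal R$ be the connected component of $0$ in the set of regular operators. It is open and contains all such $T$. We prove conclusions 1–3 for every $T\in\mathcal R$.

Join $T$ to $0$ by a polygonal path in $\mathcal R$, and subdivide it so that each piece lies in a ball given by Proposition 3.3. Composing the resulting isomorphisms gives a gauge-equivariant isomorphism
$$\theta:\mathbf W(T)\to\mathbf W(0)=\mathcal E_d\subset B(\mathcal F_0).$$
Under (B) or (S) we use the path $tT$. Since $G_T\subset G_{tT}$ for all $t$, the isomorphism $\theta$ is then $G_T$-equivariant.

Put $x_i=\theta(a_i)$, and let $\Omega\in\mathcal F_0$ be the vacuum. The gauge action on $\mathcal E_d$ is implemented by the number operator, so each $x_i$ raises degrees by exactly one. Hence $x_i^*\Omega=0$, and the vectors $x_{i_1}\cdots x_{i_n}\Omega\in H^{\otimes n}$ have Gram matrix $P_n$.

The vector $\Omega$ is cyclic for $\mathcal E_d=\theta(\mathbf W(T))$. By Wick ordering, the vectors $x_{i_1}\cdots x_{i_n}\Omega$ with $n\ge0$ span a dense subspace of $\mathcal F_0$. The $d^n$ vectors of length $n$ therefore span $H^{\otimes n}$, so they form a basis. Thus $P_n>0$.

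The formula
$$U(e_{i_1}\otimes\dots\otimes e_{i_n})=x_{i_1}\cdots x_{i_n}\Omega$$
now defines a degree-preserving unitary $\mathcal F_T\to\mathcal F_0$ with $U\ell_i=x_iU$. So the Fock representation is bounded and unitarily equivalent to $\theta$, which is faithful and has image $\mathcal E_d$. $\square$

### Proof of Theorem B

**Sufficiency.** If $\alpha+\beta<1$, then (S) holds and Theorem A applies. If $\alpha+\beta=1$, then $P_n(tT)>0$ for $0\le t<1$, so $P_n(T)\ge0$ by continuity. If $\alpha=0$, then $T\ge0$, and all $P_n\ge1$ by [JSW2, Theorem 2.5.1].

**Necessity.** We use the diagonal operators of [JSW2, Example 2.5.2]:
$$T(e_i\otimes e_i)=\beta\,e_i\otimes e_i,\qquad T(e_i\otimes e_j)=-\alpha\,e_i\otimes e_j\quad(i\ne j).$$
All $P_n$ are diagonal, and the eigenvalue of $P_n$ at $e_1^{\otimes n}$ is positive. By (2), the eigenvalue of $P_{n+1}$ at $e_2\otimes e_1^{\otimes n}$ is that number multiplied by
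$$1-\alpha(1+\beta+\dots+\beta^{n-1}).$$
If $\alpha>0$ and $\alpha+\beta>1$, this factor is negative for large $n$. This proves part 1.

For part 2, suppose that $\alpha+\beta\ge1$. Decreasing $\alpha$ and $\beta$ if necessary, we may assume that $\alpha+\beta=1$. The relations for the operator above are
$$a_i^*a_j=0\quad(i\ne j),\qquad a_i^*a_i=1+\beta\,a_ia_i^*-\alpha\sum_{k\ne i}a_ka_k^* .$$
If $\beta=1$, a nonzero bounded representation would give $\|a_1\|^2=1+\|a_1\|^2$, so there is none. If $\beta<1$, then
$$a_1=(1-\beta)^{-1/2},\qquad a_2=\dots=a_d=0$$
is a one-dimensional representation. For $d\ge2$ the algebra $\mathcal E_d$ has no such representation, because it contains two isometries with orthogonal ranges. In neither case is $\mathbf W(T)\cong\mathcal E_d$. $\square$

## References

[B] M. Bożejko, Completely positive maps on Coxeter groups and the ultracontractivity of the $q$-Ornstein–Uhlenbeck semigroup, *Banach Center Publ.* 43 (1998).

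[BS] M. Bożejko, R. Speicher, Completely positive maps on Coxeter groups, deformed commutation relations, and operator spaces, *Math. Ann.* 300 (1994).

[Co] L. A. Coburn, The C\*-algebra generated by an isometry, *Bull. Amer. Math. Soc.* 73 (1967).

[CL] R. Correa da Silva, G. Lechner, Modular structure and inclusions of twisted Araki–Woods algebras, arXiv:2212.02298.

[Cu] J. Cuntz, Simple C\*-algebras generated by isometries, *Comm. Math. Phys.* 57 (1977).

[DN] K. Dykema, A. Nica, On the Fock representation of the $q$-commutation relations, *J. Reine Angew. Math.* 440 (1993).

[H] U. Haagerup, An example of a non nuclear C\*-algebra, which has the metric approximation property, *Invent. Math.* 50 (1979).

[JPS1] P. E. T. Jørgensen, D. P. Proskurin, Yu. S. Samoĭlenko, The kernel of Fock representations of Wick algebras with braided operator of coefficients, *Pacific J. Math.* 198 (2001).

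[JPS2] P. E. T. Jørgensen, D. P. Proskurin, Yu. S. Samoĭlenko, On C\*-algebras generated by pairs of $q$-commuting isometries, *J. Phys. A* 38 (2005).

[JSW1] P. E. T. Jørgensen, L. M. Schmitt, R. F. Werner, $q$-canonical commutation relations and stability of the Cuntz algebra, *Pacific J. Math.* 165 (1994), 131–151.

[JSW2] P. E. T. Jørgensen, L. M. Schmitt, R. F. Werner, Positive representations of general commutation relations allowing Wick ordering, *J. Funct. Anal.* 134 (1995), 33–99; arXiv:funct-an/9312004.

[K] A. Kuzmin, CCR and CAR algebras are connected via a path of Cuntz–Toeplitz algebras, *Comm. Math. Phys.* 399 (2023); arXiv:2203.10058.

[KN] M. Kennedy, A. Nica, Exactness of the Fock space representation of the $q$-commutation relations, *Comm. Math. Phys.* 308 (2011); arXiv:1009.0508.

[KOPWY] A. Kuzmin, V. Ostrovskyi, D. Proskurin, M. Weber, R. Yakymiv, On $q$-tensor products of Cuntz algebras, *Internat. J. Math.* 33 (2022), 2250017; arXiv:2112.06690.

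[KP] A. Kuzmin, N. Pochekai, Faithfulness of the Fock representation of the C\*-algebra generated by $q_{ij}$-commuting isometries, *J. Operator Theory* 80 (2018), 77–93.

[M] J. Moser, On the volume elements on a manifold, *Trans. Amer. Math. Soc.* 120 (1965).
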